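\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{booktabs}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\defn}[1]{\textbf{\emph{#1}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\RNC}{\mathsf{RNC}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}

\title{Parallel $(\Delta+1)$-Edge Coloring in Polylogarithmic Span}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that a $(\Delta+1)$-edge coloring of an $n$-vertex simple graph can be computed in polylogarithmic span, for every value of the maximum degree $\Delta$. We give a deterministic $\NC$ reduction to minimum-weight perfect matching with polynomially bounded weights. The reduction yields two algorithms. The first is randomized and has polynomial work and polylogarithmic span, which places Vizing's theorem in $\RNC$. The second is deterministic and has quasi-polynomial work and polylogarithmic span. The best previous span was $\tilde O(\min\{\Delta,\sqrt n\})$, due to Giliberti, Hajiaghayi, and Yun~\cite{GHY}, which improved on the $\tilde O(\Delta^2)$ span of Fineman and Mohammadi~\cite{FM}.
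\end{abstract}

\section{Introduction}

A \defn{proper edge coloring} of a simple graph gives different colors to any two edges that share an endpoint. A graph of maximum degree $\Delta$ needs at least $\Delta$ colors, and Vizing~\cite{vizing} showed that $\Delta+1$ are enough. Telling the two cases apart is NP-complete~\cite{holyer}, so $\Delta+1$ is the natural target for an efficient algorithm.

\begin{problem}[$(\Delta+1)$-Edge Coloring]\label{prob:color}
Given a simple graph with $n$ vertices, $m$ edges, and maximum degree $\Delta$, color its edges properly with $\Delta+1$ colors.
\end{problem}

Sequentially, Problem~\ref{prob:color} can be solved in randomized near-linear time~\cite{ABBCSZ1} and in deterministic almost-linear time~\cite{ABBCSZ2}. Whether it can be solved in polylogarithmic span with polynomial work is a question that goes back to Karloff and Shmoys~\cite{KS} and is listed by Greenlaw, Hoover, and Ruzzo~\cite[Problem B.9.3]{GHR}. Fineman and Mohammadi~\cite{FM} recently obtained $\tilde O(\Delta^2)$ span with randomization and $\tilde O(\Delta^3)$ span without it.\footnote{The notation $\tilde O$ suppresses factors polylogarithmic in $n$.} Giliberti, Hajiaghayi, and Yun~\cite{GHY} then reached $\tilde O(\min\{\Delta,\sqrt n\})$ span deterministically, and left polylogarithmic span open.

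These algorithms extend a partial coloring by rotating Vizing fans and flipping two-colored paths. Paths can be flipped together when their color pairs are equal or disjoint. However, only $O(\Delta)$ of the $\Theta(\Delta^2)$ pairs can be disjoint, and this costs a factor of $\Delta$ in the number of rounds even in~\cite{GHY}. We avoid this bottleneck by constructing almost all color classes directly, as solutions to the following problem.

\begin{problem}[Minimum-weight perfect matching]\label{prob:match}
Given a graph that has a perfect matching, with polynomially bounded nonnegative integer edge weights, find a perfect matching of minimum weight.
\end{problem}

\subsection*{Results}

\begin{theorem}[Deterministic reduction]\label{thm:reduction}
Problem~\ref{prob:color} can be solved by a deterministic PRAM algorithm with $n^{O(1)}$ work and $\log^{O(1)}n$ span, together with $\log^{O(1)}n$ rounds of parallel calls to Problem~\ref{prob:match}. The calls have total size $n^{O(1)}$.
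\end{theorem}

\begin{corollary}[Randomized $(\Delta+1)$-edge coloring]\label{cor:rnc}
There is a randomized PRAM algorithm with $n^{O(1)}$ work and $\log^{O(1)}n$ span that solves Problem~\ref{prob:color} with high probability, for every $\Delta$.
\end{corollary}

\begin{corollary}[Deterministic $(\Delta+1)$-edge coloring]\label{cor:qnc}
There is a deterministic PRAM algorithm for Problem~\ref{prob:color} with quasi-polynomial work and $\log^{O(1)}n$ span.
\end{corollary}

Corollary~\ref{cor:rnc} answers the question above for randomized algorithms. We do not prove that Problem~\ref{prob:color} is in deterministic $\NC$. By Theorem~\ref{thm:reduction}, that would follow from an $\NC$ algorithm for Problem~\ref{prob:match}. Such an algorithm is now known for bipartite graphs~\cite{CGGRT}, but our instances are not bipartite. Our improvement is also in span only. The work is a larger polynomial than that of~\cite{FM}, and the exponent of the logarithm is a large constant that we have not tried to reduce.

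\subsection*{Overview of the Algorithm}

Let $k=\Delta+1$, and attach half-edges to the vertices until every degree is $k$. A $k$-edge coloring is then a partition of this padded graph into $k$ perfect matchings, where a half-edge covers its one vertex. In the padded graph, a set of two or more vertices has at least $1.01k$ edges and half-edges leaving it, unless it is very close to an isolated clique of size $k$. We call the exceptions \emph{tight} sets, and first suppose that there are none.

\paragraph{Peeling many perfect matchings at once.}
The weight $1/k$ on every edge and half-edge is a fractional perfect matching, and it satisfies Edmonds' nontrivial odd-set constraints with room to spare. We split the graph into parts of polylogarithmic degree, each a spectral approximation of a scaled copy of the whole. Because of the spare room, each part still contains a perfect matching. Taking one matching from each of many parts removes a $1/\log^{O(1)}n$ fraction of the degree in one round.

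Arbitrary matchings could exhaust a small cut and destroy the spare room. We therefore price the edges by matrix multiplicative weights and take matchings of minimum price. This keeps the remaining graph spectrally large until its degree is polylogarithmic.

\paragraph{Absorbing the leftover.}
The leftover graph has polylogarithmic degree, so known algorithms color it, but they use one color too many. To recover that color, we set aside at the start a regular bipartite subgraph, the \emph{absorber}. After the leftover is colored, every vertex misses one of its colors. We spread these missing colors evenly, and then find a perfect matching of the absorber whose edges join vertices that miss the same color. This matching needs no new color. The rest of the absorber is bipartite and needs only as many colors as its degree.

\paragraph{Tight sets.}
Tight sets are disjoint and easy to find, and fewer than $k/100$ edges leave each one. We color all edges that are not inside a tight set first. Inside each tight set, we complete the few colors that occur on its boundary. The other colors then cannot leave the set. We delete one vertex, which destroys tightness, color what remains, and insert the vertex again.

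\subsection*{Related Work}

Lev, Pippenger, and Valiant~\cite{LPV} color bipartite graphs with $\Delta$ colors in $\NC$. For general graphs, Karloff and Shmoys~\cite{KS} gave a randomized polylogarithmic-span algorithm with $\Delta+\tilde O(\sqrt\Delta)$ colors, and Ghaffari and Grunau~\cite{GG} obtain $\Delta+O(\sqrt{\Delta\log n})$ colors deterministically with near-linear work. Table~\ref{tab:related} lists the main bounds for $\Delta+1$ colors.

\begin{table}[t]
\centering\small
\begin{tabular}{lccc}
\toprule
\textbf{Algorithm} & \textbf{Work} & \textbf{Span} & \\
\midrule
Karloff and Shmoys~\cite{KS} & $\tilde O(m\Delta^8)$ & $\tilde O(\Delta^7)$ & Deterministic\\
Elkin and Khuzman~\cite{EK} & $\tilde O(m\Delta^5)$ & $\tilde O(\Delta^4)$ & Deterministic\\
Fineman and Mohammadi~\cite{FM} & $\tilde O(m\Delta^3)$ & $\tilde O(\Delta^3)$ & Deterministic\\
Fineman and Mohammadi~\cite{FM} & $\tilde O(m\Delta^2)$ & $\tilde O(\Delta^2)$ & Randomized\\
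Giliberti et al.~\cite{GHY} & $\tilde O(n^3\Delta\min\{\Delta,\sqrt n\})$ & $\tilde O(\min\{\Delta,\sqrt n\})$ & Deterministic\\
Corollary~\ref{cor:rnc} & $n^{O(1)}$ & $\log^{O(1)}n$ & Randomized\\
Corollary~\ref{cor:qnc} & $2^{\log^{O(1)}n}$ & $\log^{O(1)}n$ & Deterministic\\
\bottomrule
\end{tabular}
\caption{Parallel algorithms for $(\Delta+1)$-edge coloring.}
\label{tab:related}
\end{table}

Several of our steps adapt earlier ideas. Spreading missing colors one bit at a time is due to Fineman and Mohammadi~\cite{FM}, and it was derandomized in~\cite{GHY}. Inserting a vertex whose neighbors each miss two colors is the proof of Vizing's theorem by Ehrenfeucht, Faber, and Kierstead~\cite{EFK}. Giliberti et al.~\cite{GHY} perform such an insertion in polylogarithmic span, and Lemma~\ref{lem:star} is a variant of their result with a different proof.

Kahn~\cite{Kahn} used the matching polytope to obtain asymptotically optimal edge colorings, and Assadi~\cite{Assadi} peels matchings sequentially to reach $\Delta+O(\log n)$ colors. Goel, Kapralov, and Khanna~\cite{GKK} studied perfect matchings in sampled regular bipartite graphs. Finishing with a regular bipartite subgraph is familiar from work on $1$-factorizations~\cite{PR,FJ}. Our spectral tools combine sampling by effective resistance~\cite{SS}, matrix exponential potentials~\cite{AK,Zouzias}, and the small-step walk of Ghaffari, Grunau, and Rozho\v{n}~\cite{GGR}.

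\subsection*{Roadmap}
Section~\ref{sec:prelim} fixes notation and states the results we cite. Section~\ref{sec:blocks} develops the building blocks. Section~\ref{sec:main} colors graphs without tight sets. Section~\ref{sec:tight} handles tight sets and proves the main results. Appendix~\ref{sec:appendix} contains two routine proofs and the treatment of numerical precision.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n$ is the number of vertices of the input graph. We fix
\[
\eps:=1/100\qquad\text{and}\qquad \ell:=\lceil C\log n\rceil,
\]
where $C$ is a sufficiently large absolute constant. Every auxiliary graph, matrix, and list of vectors has size $n^{O(1)}$, with an exponent independent of $C$. Thus $\ell$ exceeds any fixed constant and any fixed multiple of the logarithm of these sizes.

Let $G=(V,E)$ be a simple graph of maximum degree at most $k-1$. A \defn{half-edge} is attached to one vertex and adds one to its degree. Let $G^+$ be $G$ with $k-\deg(v)$ half-edges at each vertex $v$. We call edges and half-edges \defn{elements}, and identify a subgraph of $G^+$ with its set of elements. A \defn{perfect matching} is a set of elements covering each vertex exactly once. For a subgraph $R$ and $S\subseteq V$, let $\partial_R S$ consist of the edges of $R$ with exactly one endpoint in $S$ and the half-edges of $R$ at vertices of $S$.

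In a proper coloring, a color is \defn{missing} at $v$ if no element at $v$ has it. The elements of two colors $\alpha,\beta$ form paths and cycles, where an isolated vertex counts as a path. A vertex missing $\alpha$ or $\beta$ is an end of its path. \defn{Flipping} a component exchanges $\alpha$ and $\beta$ on it. This keeps the coloring proper and exchanges $\alpha$ and $\beta$ as missing colors at the ends. Components of one color pair, or of disjoint pairs, can be flipped simultaneously.

\begin{definition}[Tight set]
A set $S\subseteq V$ with $|S|\ge2$ is \defn{tight} (for $k$) if
\[
|\partial_{G^+}S|=k|S|-2|E(G[S])|<(1+\eps)k.
\]
\end{definition}

\begin{lemma}\label{lem:tight}
Let $k\ge500$, let $S$ be tight, and let $d_S(v)$ be the number of neighbors of $v$ in $S$.
\begin{enumerate}[label=(\alph*),nosep]
\item We have $k\le|S|<(1+\eps)k$ and $\sum_{v\in S}(k-1-d_S(v))<\eps k$. In particular, fewer than $\eps k$ edges leave $S$.
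\item Each $v\in S$ is nonadjacent to fewer than $2\eps k$ other vertices of $S$.
\item For each $v\in S$, we have $S=\{w:|N(v)\cap N(w)|>k/2\}$. Hence tight sets are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\partial_{G^+}S|=\sum_{v\in S}(k-d_S(v))$, and each term is at least $\max\{1,k+1-|S|\}$. If $2\le|S|\le k-1$, the sum is at least $2(k-1)$, which is too large. So $k\le|S|\le|\partial_{G^+}S|$, and subtracting $|S|$ from the sum gives (a). Part (b) follows from $d_S(v)>k-1-\eps k$ and $|S|<(1+\eps)k$. By (b), two vertices of $S$ have at least $k-2-4\eps k>k/2$ common neighbors. If $w\notin S$, each common neighbor of $v$ and $w$ accounts for a different edge leaving $S$, so there are fewer than $\eps k$ of them.
\end{proof}

\paragraph{Laplacians.}
For an edge $e=uv$ let $\bb_e^\pm:=\one_u\pm\one_v$, and for a half-edge $e$ at $v$ let $\bb_e^\pm:=\one_v$. For a set $F$ of elements, define
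\[
L^\pm(F):=\sum_{e\in F}\bb_e^\pm(\bb_e^\pm)^{\mathsf T}
\qquad\text{and}\qquad
\cL(F):=L^-(F)\oplus L^+(F).
\]
Note that $\one_S^{\mathsf T}L^-(F)\one_S=|\partial_FS|$. When $\cL(R)$ is invertible, we write
\[
A_R(F):=\cL(R)^{-1/2}\,\cL(F)\,\cL(R)^{-1/2}.
\]
These matrices are positive semidefinite and additive in $F$, and $A_R(R)=I$. We use $\preceq$ for the semidefinite order and $\|\cdot\|$ for the operator norm.

\begin{lemma}\label{lem:resistance}
We have $\cL(G^+)\succeq I$, and $\|A_{G^+}(e)\|\le8/k$ for every element $e$.
\end{lemma}

\begin{proof}
If $J$ is the adjacency matrix of $G$, then $L^\pm(G^+)=kI\pm J$ and $\|J\|\le k-1$. This gives the first claim. There are at most $(k-1)^{t-1}$ closed walks of length $t\ge1$ from a vertex. Expanding the inverse as a geometric series gives
\[
\bigl((kI\pm J)^{-1}\bigr)_{vv}\le\frac1k\Bigl(1+\sum_{t\ge1}\frac{(k-1)^{t-1}}{k^t}\Bigr)=\frac2k .
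\]
By the triangle inequality, $(\bb_e^\pm)^{\mathsf T}(kI\pm J)^{-1}\bb_e^\pm\le8/k$ for both signs. The larger of these two numbers is $\|A_{G^+}(e)\|$.
\end{proof}

We also use the Golden--Thompson inequality, $\tr e^{X+Y}\le\tr(e^Xe^Y)$ for symmetric $X$ and $Y$.

\paragraph{Parallel model.}
We use the PRAM and measure work and span. A task is \defn{in $\NC$} if it has a deterministic algorithm with $n^{O(1)}$ work and $\log^{O(1)}n$ span. At this granularity the variant of the PRAM does not matter. Sorting, prefix sums, connected components, spanning forests, and maximal independent sets~\cite{Luby} are in $\NC$. We treat real matrix computations as exact and justify this in Appendix~\ref{sec:appendix}. We rely on the following results.

\begin{lemma}[Small degree~\cite{FM}]\label{lem:small}
A $(\Delta+1)$-edge coloring can be computed deterministically in $O(m\Delta^3\log^2n)$ work and $O(\Delta^3\log^4n)$ span.
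\end{lemma}

\begin{lemma}[Bipartite graphs~\cite{LPV}]\label{lem:bip}
A bipartite graph of maximum degree at most $d$ can be properly edge colored with $d$ colors in $\NC$.
\end{lemma}

\begin{lemma}[Weighted set balancing~\cite{GG}, restated]\label{lem:balance}
Given a list $\cT$ of vectors in $\mathbb R^N$, one can compute in $\NC$ a vector $s\in\{-1,1\}^N$ with $\langle a,s\rangle^2\le\ell\,\|a\|_2^2$ for all $a\in\cT$.
\end{lemma}

\begin{lemma}[Matching algorithms~\cite{MVV,ST}]\label{lem:oracle}
Problem~\ref{prob:match} can be solved with high probability in polynomial work and polylogarithmic span. It can also be solved deterministically in quasi-polynomial work and polylogarithmic span.
\end{lemma}

The next two lemmas are standard, and we defer their proofs to the appendix. The first restates Edmonds' matching polytope theorem~\cite{Edmonds} with half-edges.

\begin{lemma}\label{lem:edmonds}
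Let $P$ have at most one half-edge at each vertex. Let $y\in\mathbb R_{\ge0}^P$ satisfy $y(\partial_P\{v\})=1$ for every vertex $v$, and $y(\partial_PS)\ge1$ for every set $S$ of odd size. Then $y$ is a convex combination of perfect matchings of $P$. For polynomially bounded nonnegative integer weights, one call to Problem~\ref{prob:match} finds a minimum-weight perfect matching of $P$.
\end{lemma}

\begin{lemma}\label{lem:cover}
Let $U$ be a set of vertices in a bipartite graph, and let $d>0$. Suppose that every vertex of $U$ has degree at least $d$ and that every vertex has at most $d$ neighbors in $U$. Then a matching covering $U$ can be found in $\NC$.
\end{lemma}

\section{Building Blocks}\label{sec:blocks}

This section provides three tools: a deterministic substitute for random partitioning, a way to split a graph into parts that contain cheap perfect matchings, and a way to insert one vertex into a coloring.

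\subsection{Balanced Partitions}

We first extend Lemma~\ref{lem:balance} from vectors to matrices. In this subsection, the accuracy $\delta\le1$ is at least $\ell^{-O(1)}$.

\begin{lemma}\label{lem:sign}
Let $A_1,\dots,A_N$ be positive semidefinite, with $\sum_jA_j\preceq I$ and $A_j\preceq\rho I$, where $\rho\le\delta^3/\ell^5$. Let $\cT$ be a list of vectors in $\mathbb R^N$. In $\NC$ one can find $s\in\{-1,1\}^N$ such that $\|\sum_js_jA_j\|\le\delta$ and $|\langle a,s\rangle|\le(\ell^3/\delta)\|a\|_2$ for all $a\in\cT$.
\end{lemma}

\begin{proof}
Let $T:=\lceil2\ell/\delta\rceil$ and $\tilde A_j:=A_j\oplus(-A_j)$. We move a point $x\in[-1,1]^N$, starting from $0$, in steps of $\pm1/T$ per coordinate. Call $j$ \emph{alive} if $|x_j|<1$. Let $N'$ be the number of alive coordinates, and let $W:=\exp(T\sum_jx_j\tilde A_j)$.

While $N'>16T^2\ell$, apply Lemma~\ref{lem:balance} on the alive coordinates to the following vectors: every $a\in\cT$, the vector $x$, and the vector $((W^{1/2}\tilde A_j)_{uv})_j$ for every matrix position $(u,v)$. Extend the resulting signs by zeros to a vector $z$, and let $H:=\sum_jz_j\tilde A_j$. Negating $z$ if necessary, we may assume $\tr(WH)\le0$. Replace $x$ by $x+z/T$. When the loop ends, round each alive coordinate to a nearest sign to obtain $s$.

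\emph{Number of steps.} Let $\Psi:=\sum_j(1-x_j^2)$, so that $\Psi\le N'$. Since $|\langle x,z\rangle|\le\sqrt{\ell N'}\le N'/(4T)$, a step decreases $\Psi$ by
\[
\frac{N'}{T^2}+\frac{2\langle x,z\rangle}{T}\ge\frac{N'}{2T^2}\ge\frac{\Psi}{2T^2}.
\]
As long as some coordinate is alive, $\Psi\ge1/T$. Hence there are at most $T^2\ell$ steps.

\emph{The matrix bound.} By the choice of $z$,
\[
\tr(WH^2)=\|W^{1/2}H\|_F^2\le\ell\sum_j\tr(W\tilde A_j^2)\le\ell\rho\tr W .
\]
Since $\|H\|\le1$, we have $e^H\preceq I+H+H^2$. By Golden--Thompson, a step multiplies $\tr W$ by at most $1+\ell\rho$. Over all steps the factor is at most $\exp(T^2\ell^2\rho)\le e$. Thus $\tr W\le e^\ell$ throughout, and $\|\sum_jx_jA_j\|\le\ell/T\le\delta/2$. The final rounding adds at most $16T^2\ell\rho\le\delta/2$.

\emph{The vector bound.} Each step changes $\langle a,x\rangle$ by at most $\sqrt\ell\,\|a\|_2/T$, and the final rounding changes it by at most $4T\sqrt\ell\,\|a\|_2$. The total is at most $(\ell^3/\delta)\|a\|_2$.
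\end{proof}

\begin{lemma}\label{lem:partition}
Let $A_1,\dots,A_N$ be positive semidefinite, with $\sum_jA_j\preceq I$ and $A_j\preceq\rho I$. Let $\cT$ be a list of vectors $a\in\mathbb R^N$ with $\|a\|_2^2\le\rho$ and $\|a\|_\infty\le\rho$. Let $g\le n^{O(1)}$ be a power of two with $g\rho\le(\delta/\ell)^{11}$. In $\NC$ one can partition $[N]$ into $g$ parts so that every part $P$ satisfies
\[
\Bigl\|g\sum_{j\in P}A_j-\sum_jA_j\Bigr\|\le\delta
\qquad\text{and}\qquad
\Bigl|g\sum_{j\in P}a_j-\sum_ja_j\Bigr|\le\delta\quad\text{for all }a\in\cT.
\]
\end{lemma}

\begin{proof}
For each $a\in\cT$, append the diagonal entry $a_j^2/\rho$ to $A_j$. The hypotheses on the matrices still hold. We halve recursively, for $\log_2g\le\ell$ levels. The invariant is that a part $P$ at depth $i$ satisfies both inequalities with $2^i$ in place of $g$ and $i\delta/\ell$ in place of $\delta$.

The invariant gives $2^i\sum_{j\in P}A_j\preceq2I$. Apply Lemma~\ref{lem:sign} to the matrices $2^{i-1}A_j$ for $j\in P$, with accuracy $\delta/(2\ell)$, and split $P$ by sign. For either child, the scaled matrix sum changes by $\pm2^i\sum_{j\in P}s_jA_j$, which has norm at most $\delta/\ell$. The appended entries give $\sum_{j\in P}a_j^2\le2^{1-i}\rho$. So the scaled sum of $a$ changes by at most
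\[
2^i\cdot\frac{2\ell^4}{\delta}\sqrt{2^{1-i}\rho}\le\frac{2\ell^4}{\delta}\sqrt{g\rho}\le\frac\delta\ell .\qedhere
\]
\end{proof}

If $X\subseteq[N]$ has size at least $1/\rho$, we may put $\one_X/|X|$ in $\cT$. Every part then contains $(1\pm\delta)|X|/g$ members of $X$, and we say that the partition \defn{balances} $X$.

\subsection{Perfect Matchings in Sparse Parts}

In this subsection, $G$ is $(k-1)$-regular and has no tight set.

\begin{definition}[Good subgraph]
An $r$-regular subgraph $R$ of $G^+$, with $r\ge1$, is \defn{good} if
\[
\cL(R)\succeq(1-\eps/2)\,\frac rk\,\cL(G^+).
\]
\end{definition}

\begin{lemma}\label{lem:parts}
Let $\delta:=\ell^{-2}$, let $R$ be good and $r$-regular, and let $g\le r\ell^{-33}/9$ be a power of two. In $\NC$ one can partition $R$ into $g$ parts so that every part $P$ has the following properties.
\begin{enumerate}[label=(\alph*),nosep]
\item $(1-\delta)\cL(R)\preceq g\,\cL(P)\preceq(1+\delta)\cL(R)$.
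\item Some convex combination $y$ of perfect matchings of $P$ has $y_e\le(1+3\delta)g/r$ for all $e\in P$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:resistance} and goodness, $\|A_R(e)\|\le\rho:=9/r$. Write $\bb_e$ for $\bb_e^+$, and define $\Pi_{ef}:=\bb_e^{\mathsf T}L^+(R)^{-1}\bb_f$ for $e,f\in R$. The matrix $\Pi$ is an orthogonal projection with diagonal entries at most $\rho$. So each row $a$ of $\Pi$ has $\|a\|_2^2\le\rho$ and $\|a\|_\infty\le\rho$. Apply Lemma~\ref{lem:partition} to the matrices $A_R(e)$ and the rows of $\Pi$. This gives (a).

Fix a part $P$. To prove (b), we start from the weight $g/r$ on each element of $P$ and correct the degrees. The degree error, scaled by $r$, is
\[
\xi:=g\sum_{f\in P}\bb_f-\sum_{f\in R}\bb_f=g\sum_{f\in P}\bb_f-r\one .
\]
Let $z_e:=\bb_e^{\mathsf T}L^+(R)^{-1}\xi$. Then $\sum_{e\in R}z_e\bb_e=\xi$, and $|z_e|\le\delta$ by the guarantee for row $e$ of $\Pi$. We claim that every $\phi\in\mathbb R^V$ satisfies
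\begin{equation}\label{eq:dual}
\langle\xi,\phi\rangle\le3\delta g\sum_{e\in P}|\langle\bb_e,\phi\rangle| .
\end{equation}
Suppose first that $\phi\in\{-1,0,1\}^V$. Each $t=|\langle\bb_e,\phi\rangle|$ lies in $\{0,1,2\}$, so $t\le t^2\le2t$. By (a),
\[
\langle\xi,\phi\rangle\le\delta\sum_{e\in R}|\langle\bb_e,\phi\rangle|
\le\delta\,\phi^{\mathsf T}L^+(R)\phi
\le\frac{\delta g}{1-\delta}\,\phi^{\mathsf T}L^+(P)\phi
\le3\delta g\sum_{e\in P}|\langle\bb_e,\phi\rangle| .
\]
For general $\phi$, write $\phi=\int_0^\infty\phi^t\,dt$, where $\phi^t_v$ is the sign of $\phi_v$ if $|\phi_v|>t$ and is $0$ otherwise. For a fixed $e$, the nonzero values of $\langle\bb_e,\phi^t\rangle$ all have the same sign. Hence both sides of~\eqref{eq:dual} are the integrals of their values at $\phi^t$, and the claim follows.

The right side of~\eqref{eq:dual} is the support function of the compact convex set $\{g\sum_{e\in P}w_e\bb_e:|w_e|\le3\delta\}$. By the separation theorem, $\xi=g\sum_{e\in P}w_e\bb_e$ for some such $w$. Put $y_e:=(1-w_e)g/r$. Then $\sum_{e\in P}y_e\bb_e=\one$, so every vertex has weight exactly one. A set $S$ with $|S|\ge3$ is not tight, so (a) and goodness give
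\[
y(\partial_PS)\ge(1-3\delta)\frac gr\,|\partial_PS|\ge(1-3\delta)(1-\delta)(1-\eps/2)(1+\eps)\ge1 .
\]
Lemma~\ref{lem:edmonds} now gives (b).
\end{proof}

The algorithm never computes $y$. We use it only to bound the weight of a minimum-weight perfect matching.

\subsection{Choosing Distinct Missing Colors}

A \defn{hole} of a coloring is a pair $(v,c)$ such that the color $c$ is missing at $v$.

\begin{lemma}\label{lem:star}
Let $H$ be properly edge colored from a palette $Q$, and suppose we are given at most $|Q|$ disjoint pairs of distinct holes. In $\NC$ one can compute a proper coloring of $H$ from $Q$ and select, for each pair, the vertex of one of its two holes and a color now missing at that vertex, so that all selected colors are distinct.
\end{lemma}

\begin{proof}
We follow the given holes through flips: flipping the $\{\alpha,\beta\}$-component of $v$ turns $(v,\beta)$ into $(v,\alpha)$. Let $\Gamma$ be the multigraph whose nodes are the colors and whose edges are the pairs, each joining the current colors of its two holes. A loop adds two to the degree. We must assign each edge to one of its ends, with no node used twice.

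A \emph{cleanup} repeatedly assigns an edge to an end of degree one, and deletes that edge and that node. Deleted colors are never flipped again. A cleanup can be done in $\NC$, as follows. The surviving edges form the $2$-core, which consists of all edges except the bridges with a tree on one side. Choose a root in each tree component, and assign every edge outside the core to its end farther from the core or the root.

Perform a cleanup. The multigraph still has at most as many edges as nodes, and each degree is zero or at least two. Let
\[
X:=\#\text{edges}-\#\text{non-isolated nodes}=\sum_{c:\,\deg c\ge2}\frac{\deg c-2}{2}.
\]
There are at least $X$ isolated nodes, and at most $X$ nodes of degree at least four. If $X=0$, the edges form disjoint cycles, and we finish by assigning them cyclically.

Otherwise, let $s$ be the minimum of $X$ and the number of nodes of degree at least three. Take the $s$ nodes of largest degree, and pair each such node $\beta$ with its own isolated node $\alpha$. If $\beta$ has degree $d$, its $d$ holes lie in $\{\alpha,\beta\}$-components, with at most two in each. Using prefix sums, flip components that contain $\lfloor d/2\rfloor$ or $\lfloor d/2\rfloor+1$ of these holes in total. Afterwards both $\alpha$ and $\beta$ have degree between $1$ and $\lfloor d/2\rfloor+1$. Since $d\ge3$, at most one of them has degree one. The color pairs are disjoint, so we do all these flips at once and then clean up again.

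The flips create $s$ non-isolated nodes and at most $s$ nodes of degree one. Hence at most $s/2$ components are trees with an edge. The cleanup raises $\#\text{edges}-\#\text{non-isolated nodes}$ by one for each such tree and otherwise preserves it. So $X$ decreases by at least $s/2$.

Every node of degree at least four is split, so after $O(\log n)$ rounds all degrees are at most three. From then on there are $2X$ nodes of degree three, so $s=X$, and $X$ at least halves in every round.
\end{proof}

\section{Coloring Graphs Without Tight Sets}\label{sec:main}

Let $q$ be the power of two with $\ell^{42}\le q<2\ell^{42}$, and let
\[
p:=q^3\qquad\text{and}\qquad\eta:=2^{-13}.
\]
In Sections~\ref{subsec:absorber}--\ref{subsec:absorb}, we assume that $k\ge p^{13}$ and that $G$ is $(k-1)$-regular with no tight set. Thus $G^+$ has exactly one half-edge at each vertex. The algorithm has three steps: it sets aside a $p$-regular absorber, peels perfect matchings from the rest until the degree is $q-1$, and colors the leftover together with the absorber.

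\subsection{Constructing the Absorber}\label{subsec:absorber}

\begin{definition}[Absorber]\label{def:absorber}
An \defn{absorber} is a $p$-regular subgraph $B$ of $G^+$ such that:
\begin{enumerate}[label=(\arabic*),nosep]
\item the edges of $B$ form a bipartite graph;
\item $\cL(B)\preceq(\eps/8)\,\cL(G^+)$;
\item every vertex has at least $\eta p/2$ neighbors in $B$ whose half-edges belong to $B$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:absorber}
An absorber can be constructed in $\NC$.
\end{lemma}

\begin{proof}
We build $B$ as a union of $p$ disjoint perfect matchings. Write $A$ for $A_{G^+}$. When we apply Lemma~\ref{lem:partition} to edges, we use the matrices $A(e)$. When we apply it to vertices, we use the matrices of their half-edges. Let $g:=p/\eta$ and $\gamma:=1/(100g)$.

\emph{A bipartite pool of edges.} Partition $V$ into $2g$ classes $V_{\sigma,i}$, for $\sigma\in\{0,1\}$ and $i\in[g]$, with accuracy $\gamma$, balancing every neighborhood of $G$. We call $\sigma$ the \emph{side}, and put $Y_i:=V_{0,i}\cup V_{1,i}$. Next partition $E$ into $1/\eta$ parts with accuracy $\gamma$, balancing, for every vertex and every class, the set of edges from the vertex into the class. Both applications of Lemma~\ref{lem:partition} are valid with $\rho=4g/k$, because $k\ge p^{13}$.

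Let $F$ consist of the edges of the first part that join opposite sides, and let $d:=\eta(k-1)/2$. Then $A(F)\preceq2\eta I$, and every vertex has $(1\pm3\gamma)d/g$ neighbors in $F$ within each $Y_i$.

\emph{The first $p-1$ matchings.} For $i=1,\dots,p-1$ in turn, consider $F$ without the matchings already chosen. Every degree is at least $(1-3\gamma)d-p$. Every vertex has at most $(1+3\gamma-1/g)d$ neighbors outside $Y_i$, which is smaller because $0.94\,d/g>p$. Lemma~\ref{lem:cover} gives a matching covering $V\setminus Y_i$. Adding the half-edges of the uncovered vertices makes it perfect.

Let $B'$ be the union of these perfect matchings, and let $U$ be the set of vertices whose half-edges lie in $B'$. Since $U\subseteq Y_1\cup\dots\cup Y_{p-1}$, these half-edges have total matrix at most $2\eta I$, and every vertex has at most $1.1\eta d$ neighbors in $F$ within $U$.

\emph{The last matching.} Partition $V$ into classes $Z_1,\dots,Z_{1/\eta}$ with accuracy $1/10$, balancing all neighborhoods in $B'$ and in $F$. These sets have size at least $p-2$, so Lemma~\ref{lem:partition} applies with $\rho=1/(p-2)$. Delete the vertices of $Z_1\setminus U$ from $F\setminus B'$. We want to cover all remaining vertices outside $(Z_2\cup Z_3\cup Z_4)\setminus U$.

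A remaining vertex whose degree in $F$ is $d_v=(1\pm3\gamma)d$ now has degree at least
\[
(1-1.1\eta)d_v-p\ge(1-1.2\eta)d .
\]
The number of its neighbors that must be covered is at most
\[
(1-3.6\eta)d_v+1.1\eta d\le(1-2.4\eta)d .
\]
So Lemma~\ref{lem:cover} applies. All uncovered vertices, including the deleted ones, lie in $(Z_1\cup\dots\cup Z_4)\setminus U$. We add their half-edges, and let $B$ be the union of this perfect matching with $B'$.

The edges of $B$ lie in $F$, which gives (1). For (2), we have $A(B)\preceq(2\eta+2\eta+4.4\eta)I\preceq(\eps/8)I$. Every vertex of $Z_1$ has its half-edge in $B$, and every vertex has at least $0.9\eta(p-2)\ge\eta p/2$ neighbors in $B'$ within $Z_1$. This gives (3). The construction has $p=\log^{O(1)}n$ sequential stages, each in $\NC$.
\end{proof}

\subsection{Peeling Perfect Matchings}\label{subsec:peel}

\begin{lemma}\label{lem:peel}
Given an absorber $B$, one can partition $G^+\setminus B$ into $k-p-q+1$ perfect matchings and a $(q-1)$-regular subgraph. This takes $\log^{O(1)}n$ rounds, each consisting of an $\NC$ computation and parallel calls to Problem~\ref{prob:match}.
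\end{lemma}

Put $\delta:=\ell^{-2}$, $\theta:=\ell^{-7}$, and $\mu:=\delta/(2\theta)$. The procedure works in \defn{phases}, starting from $G^+\setminus B$. A phase that begins with an $r$-regular graph $R$, where $r\ge q$, removes exactly $\min\{\lfloor\delta r\rfloor,\,r-q+1\}$ perfect matchings. Let $g$ be the largest power of two that is at most $r\ell^{-33}/18$. Since $r\ge\ell^{42}$, we have $\theta g\ge1$.

\paragraph{Procedure Peel (one round of a phase).}
Let $D$ be the set of elements removed so far in this phase, and let $R':=R\setminus D$.
\begin{enumerate}[label=(\arabic*)]
\item Partition $R'$ into $g$ parts by Lemma~\ref{lem:parts}. Keep $\lfloor\theta g\rfloor$ parts, or fewer if the phase needs fewer matchings.
\item Let $W:=\exp(\mu A_R(D))$, and give each element $e$ the price $c_e:=\tr(WA_R(e))/\tr W$.
\item Round the prices up to multiples of $\delta/(r|V|)$. In each kept part, find a perfect matching of minimum rounded price. Add all these matchings to $D$.
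\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:peel}]
We show by induction on the rounds that the current graph is always good. Its degree $r'$ is at least $(1-\delta)r$, so Lemma~\ref{lem:parts} then applies in step~(1).

\emph{One round.} Each part $P$ has $A_R(P)\preceq\frac{1+\delta}{g}I$, so its total price is at most $(1+\delta)/g$. By Lemma~\ref{lem:parts}(b), it contains a perfect matching of price at most
\[
(1+3\delta)\frac{g}{r'}\cdot\frac{1+\delta}{g}\le\frac{1+6\delta}{r}.
\]
A perfect matching has at most $|V|$ elements, so the matching we find has price at most $(1+7\delta)/r$. After scaling, the rounded prices are polynomially bounded integers, as Problem~\ref{prob:match} requires.

Let $M$ be the union of the $i$ matchings removed in this round. It lies in at most $\theta g$ parts, so $\mu A_R(M)\preceq2\theta\mu I=\delta I$. We have $e^t\le1+(1+\delta)t$ for $0\le t\le\delta$. By Golden--Thompson, the round multiplies $\tr W$ by at most
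\[
1+(1+\delta)\mu\sum_{e\in M}c_e\le\exp\bigl((1+9\delta)\mu i/r\bigr).
\]

\emph{One phase.} At the start of a phase, $\tr W=2|V|\le e^\ell$. After $j\le\delta r$ matchings have been removed, we therefore have
\[
\|A_R(D)\|\le\frac{\ln\tr W}{\mu}\le(1+9\delta)\frac jr+\frac\ell\mu\le\frac jr+11\delta^2,
\]
where we used $\ell/\mu=2\delta^2$. The remaining graph $R'$ has degree $r'=r-j$, and
\begin{equation}\label{eq:phase}
\cL(R')\succeq\Bigl(1-\frac jr-11\delta^2\Bigr)\cL(R)\succeq(1-12\delta^2)\,\frac{r'}{r}\,\cL(R).
\end{equation}

\emph{All phases.} Every phase except the last reduces the degree by a factor of at least $1-\delta/2$, so there are at most $\ell/\delta$ phases. The factors $1-12\delta^2$ in~\eqref{eq:phase} multiply to at least $1-12\delta\ell\ge1-\eps/4$. By Definition~\ref{def:absorber}(2), the initial graph satisfies $\cL(G^+\setminus B)\succeq(1-\eps/8)\cL(G^+)$. Since $(1-\eps/4)(1-\eps/8)\ge1-\eps/2$, the current graph is good after every round. This completes the induction.

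Each phase has $O(\delta r/(\theta g))=O(\ell^{38})$ rounds, and the procedure stops at degree exactly $q-1$.
\end{proof}

\subsection{Absorbing the Leftover}\label{subsec:absorb}

\begin{lemma}\label{lem:absorb}
Let $B$ be an absorber, and let $R$ be a $(q-1)$-regular subgraph of $G^+$ disjoint from $B$. In $\NC$ one can properly color the edges of $R\cup B$ with $p+q-1$ colors.
\end{lemma}

\begin{proof}
Color the edges of $R$ with $q$ colors by Lemma~\ref{lem:small}, and give each half-edge of $R$ a color missing at its vertex. Every vertex now misses exactly one of the $q$ colors. Let $Z$ be the set of vertices whose half-edges lie in $B$. Call the sets $N_B(v)$ and $N_B(v)\setminus Z$, for $v\in V$, the \emph{test sets}. Each has size at most $p$.

\emph{Spreading the missing colors.} We use the exchanges of Fineman and Mohammadi~\cite{FM}, with set balancing in place of coin tosses. Identify the colors with strings of $\log_2q$ bits. In round $i$, pair up the colors that differ only in bit $i$.

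For a test set $X$, a pair $\{c,c'\}$, and a component $K$ of that pair, let $a_K$ be the number of vertices of $K\cap X$ missing $c$ minus the number missing $c'$. Flipping $K$ negates $a_K$. At most two vertices of $K$ miss $c$ or $c'$, so $\sum_Ka_K^2\le2p$. Lemma~\ref{lem:balance} chooses the flips so that, for all test sets and pairs at once, the two counts differ by at most $\sqrt{2p\ell}$. Their sum does not change, so each count ends within $\sqrt{p\ell}$ of the previous average of the two.

By induction, after round $i$ the count of a color $c$ in $X$ is within $i\sqrt{p\ell}$ of the average initial count over the colors that agree with $c$ outside the first $i$ bits. After the last round, every color is missing at $|X|/q\pm\ell^2\sqrt p$ vertices of every test set $X$.

\emph{One more matching at no cost.} Keep the edges of $B$ whose endpoints miss the same color. In this bipartite graph, every degree is at least $(p-1)/q-\ell^2\sqrt p$. By Definition~\ref{def:absorber}(3), every vertex has at most $(1-\eta/2)p/q+\ell^2\sqrt p$ neighbors outside $Z$. The first number is at least the second, because
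\[
\eta p/2=\eta q^3/2\ge1+2\ell^2q^{5/2}.
\]
Lemma~\ref{lem:cover} gives a matching covering $V\setminus Z$. Together with the half-edges of the uncovered vertices, it forms a perfect matching $M\subseteq B$. Give each edge of $M$ the color missing at its endpoints. The edges of $B\setminus M$ form a bipartite graph of maximum degree at most $p-1$, which Lemma~\ref{lem:bip} colors with $p-1$ new colors.
\end{proof}

\subsection{Complete Algorithm and its Analysis}

Algorithm~\ref{alg:notight} combines the three steps. It also removes the assumptions that $G$ is regular and that $k$ is large.

\begin{algorithm}[ht]
\caption{Coloring a graph without tight sets}\label{alg:notight}
\begin{algorithmic}[1]
\STATE \textbf{Input:} a simple graph $G$ of maximum degree at most $k-1$ with no tight set for $k$
\STATE \textbf{Output:} a proper edge coloring of $G$ with $k$ colors
\STATE \textbf{if} $k<p^{13}$ \textbf{then return} the coloring of Lemma~\ref{lem:small}
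\STATE replace $G$ by a $(k-1)$-regular supergraph with no tight set
\STATE construct an absorber $B$ (Lemma~\ref{lem:absorber})
\STATE peel $k-p-q+1$ perfect matchings from $G^+\setminus B$, giving each its own color (Lemma~\ref{lem:peel})
\STATE color the leftover and $B$ with $p+q-1$ new colors (Lemma~\ref{lem:absorb})
\STATE \textbf{return} the colors of the original edges
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:notight}
Algorithm~\ref{alg:notight} is correct and runs within the bounds of Theorem~\ref{thm:reduction}.
\end{theorem}

\begin{proof}
If $k<p^{13}$, then $k$ is polylogarithmic and Lemma~\ref{lem:small} suffices. Otherwise, lines~5--7 use $(k-p-q+1)+(p+q-1)=k$ colors, within the stated bounds. It remains to implement line~4.

Take $2(k-1)$ copies of $G$, and write $(v,i)$ for the $i$th copy of $v$. Join the copies of each $v$ by a $(k-1-\deg v)$-regular bipartite graph with sides of size $k-1$, for example a circulant one. The result is simple and $(k-1)$-regular.

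Suppose it has a tight set $S$. By Lemma~\ref{lem:tight}(c), any two vertices of $S$ have more than $k/2$ common neighbors. If $v\ne w$ and $i\ne j$, then $(v,i)$ and $(w,j)$ have at most two. So any two vertices of $S$ agree in a coordinate, and therefore all of them agree in the same coordinate. If $S$ lies in one copy of $G$, then it is tight in $G$, a contradiction. If $S$ consists of copies of one vertex, then the endpoints of an edge inside $S$ have no common neighbor, again a contradiction.
\end{proof}

\section{Coloring Tight Sets}\label{sec:tight}

\subsection{Extending a Boundary Coloring}

We show that every proper coloring of the edges leaving a tight set extends to its inside.

\begin{lemma}\label{lem:extend}
Let $k\ge1000$ and let $S$ be tight. Suppose that the edges leaving $S$ are properly colored from $[k]$. This coloring can be extended to the edges of $G[S]$ by an $\NC$ computation and one call to Algorithm~\ref{alg:notight}.
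\end{lemma}

\begin{proof}
Let $Q_0$ be the set of colors on the edges leaving $S$, and let $h:=|Q_0|<\eps k$. Put $Q:=[k]\setminus Q_0$ and $k':=|Q|=k-h$. By Lemma~\ref{lem:tight}(a), some $u\in S$ has $k-1$ neighbors in $S$. Choose $2h$ distinct neighbors $y_c,t_c$ of $u$, for $c\in Q_0$, none of which has an edge leaving $S$.

For $c\in Q_0$, obtain $W_c$ from $S$ by removing $u$, $y_c$, and the vertices that already have an edge of color $c$. If the result has odd size, remove $t_c$ as well and call $c$ \emph{odd}. Thus $|W_c|$ is even and at least $k-2\eps k$.

\smallskip
\emph{Step 1: complete the boundary colors.} We find edge-disjoint perfect matchings $M_c$ of the graphs $G[W_c]$. First use a maximal independent set computation to obtain a maximal proper partial coloring in which each $c\in Q_0$ is used only inside $W_c$. Let $M_c^0$ be the class of $c$.

Call two vertices of $S$ \emph{linked} if they are joined by an edge that is still uncolored. By Lemma~\ref{lem:tight}(b), each vertex is linked to all but at most $2\eps k+h\le3\eps k$ other vertices of $S$. By maximality, no two vertices of $W_c$ left uncovered by $M_c^0$ are linked. So there are at most $4\eps k$ of them, and their number is even. Pair them up into at most $2\eps k$ \emph{requests}.

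An \emph{option} for a request $(x,x')$ of color $c$ is an ordered pair $(w,w')$ such that $ww'\in M_c^0$, $x$ is linked to $w$, and $x'$ is linked to $w'$. It replaces $ww'$ by the two \emph{new} edges $xw$ and $x'w'$. Each request has at least $2|M_c^0|-6\eps k\ge k-12\eps k$ options. Two options conflict if they belong to the same request, replace the same edge, or share a new edge. Compute a maximal conflict-free set of options.

Suppose that some request $(x,x')$ of color $c$ has no chosen option. The chosen options replace at most $2\eps k$ edges of $M_c^0$, which rules out at most $4\eps k$ of its options. They also use at most one new edge per color at each vertex. The new edges at $x$ and $x'$ therefore rule out at most $2h$ more options. Since $6\eps k<k-12\eps k$, this contradicts maximality.

Applying the chosen options gives the matchings $M_c$. Color $M_c$ and the edge $uy_c$ with $c$. Now every vertex of $S$ has an edge of every color in $Q_0$, except that $t_c$ misses $c$ when $c$ is odd.

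\smallskip
\emph{Step 2: color everything away from $u$.} Let $H$ be the graph on $S\setminus\{u\}$ formed by the uncolored edges. Each vertex of $S$ has at most $k'-1$ uncolored edges, except that $t_c$ may have $k'$ when $c$ is odd. In that case the uncolored edge $ut_c$ is not in $H$. Hence $H$ has maximum degree at most $k'-1$.

Call a neighbor $x$ of $u$ \emph{ordinary} if $ux$ is uncolored and $x$ is not $t_c$ for an odd $c$. There are at least $k-1-2h$ ordinary vertices, and each has degree at most $k'-2$ in $H$.

Suppose that $T$ is tight in $H$ for $k'$. Then $|T|\ge k'$ by Lemma~\ref{lem:tight}(a), so $T$ omits fewer than $2\eps k$ vertices of $S$. It therefore contains more than $\eps k$ ordinary vertices. Each adds at least one to $\sum_{x\in T}(k'-1-d_T(x))$, which contradicts Lemma~\ref{lem:tight}(a). So $H$ has no tight set, and Algorithm~\ref{alg:notight} colors it from $Q$.

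\smallskip
\emph{Step 3: insert $u$.} We form one pair of holes of $H$, with colors in $Q$, for each of the $k'-1$ uncolored edges at $u$. For an ordinary $x$, take two holes at $x$. For an odd $c$, take one hole at $t_c$ and one at $y_c$. No vertex occurs in two pairs. Apply Lemma~\ref{lem:star}. Its flips stay inside $H$, and no edge leaving $S$ has a color in $Q$.

For each pair, give the selected color to the edge from $u$ to the selected vertex. If that vertex is $y_c$, this recolors $uy_c$ and frees the color $c$ at $u$. We then give $c$ to $ut_c$, which is allowed because $t_c$ misses $c$. The selected colors are distinct, so the coloring is proper and complete.
\end{proof}

\subsection{Solving Problem~\ref{prob:color}}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $k:=\Delta+1$. If $k<1000$, use Lemma~\ref{lem:small}. Otherwise, for every vertex $v$ in parallel, compute the set $\{w:|N(v)\cap N(w)|>k/2\}$ and test whether it is tight. By Lemma~\ref{lem:tight}(c), this finds all tight sets, and they are disjoint.

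Let $G_0$ be $G$ without the edges inside tight sets. Deleting edges cannot decrease $k|S|-2|E(G[S])|$, so a tight set of $G_0$ would also be tight in $G$. But such a set spans no edge of $G_0$, so it is not tight there. Hence $G_0$ has no tight set, and Algorithm~\ref{alg:notight} colors it with $k$ colors.

Finally, apply Lemma~\ref{lem:extend} to all tight sets in parallel. The sets are disjoint, and each application colors only edges inside its own set, so the result is a proper $k$-edge coloring of $G$. The algorithm consists of $\NC$ computations and two rounds of calls to Algorithm~\ref{alg:notight}. Theorem~\ref{thm:notight} gives the claimed bounds.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:rnc} and~\ref{cor:qnc}]
Answer the calls in Theorem~\ref{thm:reduction} with the algorithms of Lemma~\ref{lem:oracle}. The deterministic one gives Corollary~\ref{cor:qnc}. For Corollary~\ref{cor:rnc}, run the randomized one $O(\log n)$ times in parallel for each call, and keep the lightest perfect matching found. There are $n^{O(1)}$ calls, so by a union bound all are answered correctly with probability at least $1-n^{-c}$, for any prescribed constant $c$. The final coloring can be checked in $\NC$, so the algorithm never has to return an incorrect answer.
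\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AK} S.~Arora and S.~Kale. A combinatorial, primal-dual approach to semidefinite programs. \emph{J. ACM}, 63(2), 2016.

\bibitem{Assadi} S.~Assadi. Faster Vizing and near-Vizing edge coloring algorithms. In \emph{SODA}, 2025.

\bibitem{ABBCSZ1} S.~Assadi, S.~Behnezhad, S.~Bhattacharya, M.~Costa, S.~Solomon, and T.~Zhang. Vizing's theorem in near-linear time. \emph{J. ACM}, 73(3), 2026. arXiv:2410.05240.

\bibitem{ABBCSZ2} S.~Assadi, S.~Behnezhad, S.~Bhattacharya, M.~Costa, S.~Solomon, and T.~Zhang. Vizing's theorem in deterministic almost-linear time. arXiv:2510.12619, 2025.

\bibitem{CGGRT} A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj, and T.~Thierauf. Bipartite matching is in NC. ECCC TR26-100, 2026.

\bibitem{Edmonds} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. \emph{J. Res. Nat. Bur. Standards}, 69B:125--130, 1965.

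\bibitem{EFK} A.~Ehrenfeucht, V.~Faber, and H.~A. Kierstead. A new method of proving theorems on chromatic index. \emph{Discrete Math.}, 52:159--164, 1984.

\bibitem{EK} M.~Elkin and A.~Khuzman. Efficient parallel $(\Delta+1)$-edge-coloring. arXiv:2601.13822, 2026.

\bibitem{FJ} A.~Ferber and V.~Jain. 1-factorizations of pseudorandom graphs. \emph{Random Structures Algorithms}, 57(2), 2020.

\bibitem{FM} J.~T. Fineman and S.~A. Mohammadi. More efficient parallel $(\Delta+1)$-edge coloring. arXiv:2609.35693, 2026.

\bibitem{GG} M.~Ghaffari and C.~Grunau. Work-efficient parallel derandomization II: Optimal concentrations via bootstrapping. In \emph{STOC}, 2024. arXiv:2311.13771.

\bibitem{GGR} M.~Ghaffari, C.~Grunau, and V.~Rozho\v{n}. Work-efficient parallel derandomization I: Chernoff-like concentrations via pairwise independence. In \emph{FOCS}, 2023.

\bibitem{GHY} J.~Giliberti, M.~Hajiaghayi, and C.~Yun. Parallel edge coloring in square-root depth. arXiv:2611.38343, 2026.

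\bibitem{GKK} A.~Goel, M.~Kapralov, and S.~Khanna. Perfect matchings via uniform sampling in regular bipartite graphs. \emph{ACM Trans. Algorithms}, 6(2), 2010.

\bibitem{GHR} R.~Greenlaw, H.~J. Hoover, and W.~L. Ruzzo. \emph{Limits to Parallel Computation: P-Completeness Theory}. Oxford University Press, 1995.

\bibitem{holyer} I.~Holyer. The NP-completeness of edge-coloring. \emph{SIAM J. Comput.}, 10(4):718--720, 1981.

\bibitem{Kahn} J.~Kahn. Asymptotics of the chromatic index for multigraphs. \emph{J. Combin. Theory Ser. B}, 68:233--254, 1996.

\bibitem{KS} H.~J. Karloff and D.~B. Shmoys. Efficient parallel algorithms for edge coloring problems. \emph{J. Algorithms}, 8(1):39--52, 1987.

\bibitem{LPV} G.~F. Lev, N.~Pippenger, and L.~G. Valiant. A fast parallel algorithm for routing in permutation networks. \emph{IEEE Trans. Comput.}, 30(2):93--100, 1981.

\bibitem{Luby} M.~Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM J. Comput.}, 15(4):1036--1053, 1986.

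\bibitem{MD} N.~S. Mendelsohn and A.~L. Dulmage. Some generalizations of the problem of distinct representatives. \emph{Canad. J. Math.}, 10:230--241, 1958.

\bibitem{MVV} K.~Mulmuley, U.~V. Vazirani, and V.~V. Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica}, 7(1):105--113, 1987.

\bibitem{PR} L.~Perkovi\'c and B.~Reed. Edge coloring regular graphs of high degree. \emph{Discrete Math.}, 165/166:567--578, 1997.

\bibitem{SS} D.~A. Spielman and N.~Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.}, 40(6):1913--1926, 2011.

\bibitem{ST} O.~Svensson and J.~Tarnawski. The matching problem in general graphs is in quasi-NC. In \emph{FOCS}, 2017. arXiv:1704.01929.

\bibitem{vizing} V.~G. Vizing. On an estimate of the chromatic class of a $p$-graph. \emph{Diskret. Analiz}, 3:25--30, 1964.

\bibitem{Zouzias} A.~Zouzias. A matrix hyperbolic cosine algorithm and applications. In \emph{ICALP}, 2012.

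\end{thebibliography}

\appendix
\section{Additional Details}\label{sec:appendix}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:edmonds}}]
Edmonds' theorem states that a nonnegative vector on the edges is a convex combination of matchings if it has weight at most one at each vertex and at most $(|S|-1)/2$ inside each odd set $S$. The restriction of $y$ to the edges meets these conditions, because its weight inside $S$ is $(|S|-y(\partial_PS))/2$. In the resulting convex combination, the matchings that leave $v$ uncovered have total coefficient equal to the weight of the half-edge at $v$, or zero if there is none. Adding the half-edges of the uncovered vertices to each matching therefore expresses $y$ as a convex combination of perfect matchings.

For the second claim, take two copies of $P$, and replace the two copies of each half-edge by one edge of twice the weight between them. A perfect matching of this graph is a pair of perfect matchings of $P$ that use the same half-edges, and its weight is the sum of their weights. If it has minimum weight, then so do both members of the pair.
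\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:cover}}]
Let $V_0,V_1$ be the two sides. For $\sigma\in\{0,1\}$, keep exactly $\lceil d\rceil$ edges at each vertex of $U\cap V_\sigma$, and no other edges. This subgraph has maximum degree at most $\lceil d\rceil$. Color it by Lemma~\ref{lem:bip}, and let $M_\sigma$ be any color class. Then $M_\sigma$ covers $U\cap V_\sigma$.

We combine the two matchings as in the Mendelsohn--Dulmage theorem~\cite{MD}, choosing one of them in each component of $M_0\cup M_1$. On a cycle or a path of odd length, one of the matchings covers every vertex. On a path of even length, both ends lie on the same side $V_\sigma$. There $M_\sigma$ covers every vertex except one end, and that end is not in $U$.
\end{proof}

\paragraph{\textbf{Numerical precision.}}
The only operations beyond rational arithmetic are inverse square roots and exponentials of symmetric matrices. By Lemma~\ref{lem:resistance} and goodness, every matrix whose inverse or inverse square root we take has eigenvalues between $n^{-O(1)}$ and $n^{O(1)}$. Every matrix that we exponentiate has polylogarithmic norm. In both cases, a power series with polynomially many terms achieves additive error $2^{-n^c}$, for any prescribed constant $c$. Its terms can be computed in parallel by repeated squaring on rationals with polynomially many bits.

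Errors of this size are harmless. Over the polylogarithmically many steps of Lemmas~\ref{lem:sign} and~\ref{lem:peel}, they change the potential $\tr W$ by a factor of $1+o(1)$. The inequalities in which the computed matrices appear have at least inverse-polynomial room. Before applying Lemma~\ref{lem:balance}, we may also normalize each vector and round it to $O(\log n)$ bits, which affects only the constant $C$.

\end{document}
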